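\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1: #2}\par\nobreak\smallskip}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\title{Cyclic functions and the closure of $H^\infty$ in the Bloch space}
\author{Claude}
\date{Autonomous unpublished manuscript}

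\begin{abstract}
We characterize the cyclic functions of the little Bloch space, and the bounded weak-star cyclic functions of the Bloch space, by a real-variable condition on the modulus. With its help we construct a cyclic singular inner function whose square is not cyclic. Hence no theorem of Korenblum--Roberts type holds in the Bloch space. An additive form of the method gives a formula, up to absolute constants, for the distance from a Bloch function to $H^\infty$. This describes the closure of $H^\infty$ in the Bloch norm, as asked for by Anderson, Clunie and Pommerenke in 1974.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background on cyclicity and bounded approximation}

Let $\beta$ be the hyperbolic distance in the unit disc $\D$, with density $(1-|z|^2)^{-1}$. The Bloch space $\B$ consists of the analytic functions that are Lipschitz with respect to $\beta$. We write
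\[
 \norm f_*=\sup_{z\in\D}(1-|z|^2)|f'(z)|,\qquad \norm f_\B=|f(0)|+\norm f_* .
\]
The little Bloch space $\B_0$ is the norm closure of the polynomials, and $\B$ is its bidual. For $f\in\B$, let $[f]$ be the weak-star closure of the polynomial multiples of $f$. We call $f$ \emph{cyclic} if $[f]=\B$. For $f\in\B_0$, this is equivalent to norm density of the polynomial multiples in $\B_0$.

The model for a description of cyclic functions is the theorem of Korenblum \cite{Kor} and Roberts \cite{Rob}. It states that the singular inner function
\[
 S_\mu(z)=\exp\Bigl(-\int_\T\frac{\zeta+z}{\zeta-z}\,d\mu(\zeta)\Bigr)
\]
is cyclic in the Bergman spaces if and only if $\mu$ vanishes on all Beurling--Carleson sets of length zero. In the Bloch space, Brown and Shields \cite{BS} proved that outer functions are cyclic, and Anderson, Fern\'andez and Shields \cite{AFS} found a cyclic singular inner function. Limani and Nicolau \cite{LN2} showed that the Korenblum--Roberts condition is not sufficient in $\B$, and that $\B$ contains an invertible non-cyclic function. Limani \cite{Lim} recently obtained such a function in $\B_0$, using a harmonic-measure criterion motivated by the work of Borichev and Hedenmalm \cite{BH}. We know of no earlier condition on the modulus that is both necessary and sufficient for cyclicity, even for inner functions.

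An older approximation problem, due to Anderson, Clunie and Pommerenke \cite{ACP}, is to describe the closure of $H^\infty$ in the Bloch norm. The analogous problems in $\mathrm{BMO}$ and $\mathrm{BMOA}$ were solved by Garnett and Jones \cite{GJ} and by Jones \cite{Jon}. The closures of $\mathrm{BMOA}$ and of $H^p\cap\B$ in $\B$ were described by Jones (see \cite{GZ}) and by Monreal Gal\'an and Nicolau \cite{MN}, in terms of the size of $|f'|$. For $H^\infty$, the triangle inequality gives
\begin{equation}\label{metric}
 \ell(f):=\limsup_{\beta(z,w)\to\infty}\frac{|f(z)-f(w)|}{\beta(z,w)}\le\dist_\B(f,H^\infty).
\end{equation}
Thus $\log(1-z)$ lies outside the closure, although its derivative is comparable in modulus to that of the bounded function $(1-z)^i$. A conjecture from \cite{LM} amounts to saying that $\ell(f)=0$ characterizes the closure. It was disproved in \cite{LN1}.

\subsection{Main results in the Bloch space}

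Put $D(z)=\{w:\beta(z,w)<1\}$, and let $\A v(z)$ be the mean of $v$ over $\partial D(z)$ with respect to hyperbolic length. We call a real function $G$ \emph{$\eps$-slow} if $|G(z)-G(w)|\le\eps$ whenever $w\in D(z)$. For a positive continuous function $G$, define
\[
 \TT G(z)=\min\Bigl\{\exp\bigl(\A\log G(z)\bigr),\ 1+\inf_{D(z)}G\Bigr\}.
\]
If $f$ is analytic and zero-free and $t>0$, then the iterates $\TT^n(t|f|)$ decrease with $n$. Their values at the origin decide whether $f$ is cyclic.

\begin{thm}\label{THM:cyclic}
Let $f$ be a zero-free function in $\B_0$ or in $H^\infty$. The following are equivalent.
\begin{enumerate}
 \item[(i)] $f$ is cyclic.
 \item[(ii)] $\displaystyle\lim_{t\to\infty}\lim_{n\to\infty}\TT^n(t|f|)(0)=\infty$.
 \item[(iii)] There are $1$-slow functions $G\ge0$, with $\log G$ subharmonic and $G/|f|$ bounded, for which $G(0)$ is arbitrarily large.
\end{enumerate}
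\end{thm}

Conditions (ii) and (iii) are sufficient for every zero-free $f\in\B$. We do not know whether they are necessary for unbounded functions outside $\B_0$.

For $f=S_\mu$, one might hope to replace the iteration in (ii) by a family of exceptional sets, as in the Bergman spaces. Our second result rules this out.

\begin{thm}\label{THM:threshold}
There is a positive singular measure $\mu$ such that $S_{t\mu}$ is cyclic in $\B$ for $0<t<1$ and is not cyclic for $t>1$.
\end{thm}

\begin{cor}\label{COR:square}
There is a cyclic singular inner function in $\B$ whose square is not cyclic. In particular, the null sets of $\mu$ do not determine whether $S_\mu$ is cyclic. There is also a bounded cyclic function in $\B_0$ whose square is not cyclic.
\end{cor}

This cannot happen in the Hardy or Bergman spaces, where bounded functions are multipliers.

We turn to the closure of $H^\infty$. For a real function $u$, let
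\[
 \K u=\text{the least superharmonic majorant of the function } z\mapsto\sup_{D(z)}u .
\]
For $f\in\B$ and $|\lambda|=1$, write $u_\lambda=\Re(\lambda f)$, and put
\[
 a_n(f)=\sup_{|\lambda|=1}\ \sup_{z\in\D}\ \bigl(\K^nu_\lambda(z)-u_\lambda(z)\bigr).
\]
Informally, $a_n(f)$ is the largest expected change in $f$ along a Brownian path which may be displaced $n$ times, each time by less than one hyperbolic unit.

\begin{thm}\label{THM:distance}
There is an absolute constant $C$ such that, for every $f\in\B$,
\[
 \lim_{n\to\infty}\frac{a_n(f)}n\le\dist_\B(f,H^\infty)\le C\lim_{n\to\infty}\frac{a_n(f)}n .
\]
The limit exists and equals $\inf_n a_n(f)/n$. In particular, $f$ belongs to the closure of $H^\infty$ in $\B$ if and only if $a_n(f)=o(n)$.
\end{thm}

If the superharmonic majorants are omitted from the definition of $\K$, the limit becomes $\ell(f)$. They are therefore the ingredient missing from \eqref{metric}. For conformal maps they can be dispensed with, and the answer is geometric.

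\begin{cor}\label{COR:conformal}
If $f\in\B$ is univalent, then $\dist_\B(f,H^\infty)\asymp\ell(f)$. Thus $f$ belongs to the closure of $H^\infty$ if and only if $|a-b|=o(\beta_\Omega(a,b))$ as $\beta_\Omega(a,b)\to\infty$, where $\beta_\Omega$ is the hyperbolic distance in $\Omega=f(\D)$.
\end{cor}

\subsection{Outline of the proofs}

Both problems ask for an analytic function which varies slowly and obeys a pointwise constraint. We first relax analyticity to subharmonicity, and solve the relaxed problem by iteration. The main work is to return to an analytic function while changing the Lipschitz constant by only an absolute factor.
\begin{enumerate}
 \item[(i)] \emph{The multiplicative problem.} In Section~\ref{SEC:criterion}, we remove the Riesz mass of $\log G$ and show that the resulting analytic function is in $\B$. This gives Theorem~\ref{THM:cyclic}.
 \item[(ii)] \emph{The example.} In Section~\ref{SEC:example}, we apply the criterion on a punctured domain, whose hyperbolic metric is very large except on the teeth of a comb.
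 \item[(iii)] \emph{The additive problem.} In Section~\ref{SEC:distance}, two duality estimates lead from superharmonic to harmonic approximants, and then to analytic ones. This section is independent of the other two.
\end{enumerate}

\medskip
\paragraph{\textbf{Notation.}}
We write $dm$ for normalized length on $\T$ and $dA$ for area. Put $\varphi_z(w)=(z-w)/(1-\bar zw)$ and $\rho(z,w)=|\varphi_z(w)|$. The constants in $\lesssim$ and $\asymp$ are absolute. Note that an $\eps$-slow function satisfies $|G(z)-G(w)|\le\eps(1+\beta(z,w))$ for all $z,w$.

\subsection{Attributions}
Reducing a multiplier problem to a superharmonic envelope is an idea of Koosis \cite{Koo}. The kernel used in Theorem~\ref{THM:multiplier} is that of Luecking \cite{Lue}, who developed the division method of Horowitz \cite{Hor}. The point added here is the Bloch estimate. Covering maps were used to produce non-cyclic Bloch functions in \cite{LN2}, and the Brownian viewpoint was suggested by \cite{Lim}. The Cauchy--Schwarz argument in Proposition~\ref{PROP:analytic} is modelled on the proof of $H^1$--$\mathrm{BMO}$ duality, see \cite[Chapter~VI]{Gar}.

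\section{A necessary and sufficient condition}\label{SEC:criterion}

\subsection{From subharmonic functions to Bloch functions}

\begin{thm}[A multiplier theorem]\label{THM:multiplier}
Let $G\ge0$ be $1$-slow and not identically zero, and suppose that $v=\log G$ is subharmonic, with Riesz measure $\nu=\Delta v/2\pi$. Let $Z$ be a sequence in $\D$, possibly empty, whose counting measure satisfies $\nu_Z\le\nu$. Then there is an analytic function $g$ with zero sequence $Z$ such that
\[
 \norm g_*\lesssim1,\qquad |g(0)|\ge G(0),
\]
and $\log|g|\le h$ for every harmonic majorant $h$ of $v$.
\end{thm}

\begin{proof}
\step{1}{The Riesz mass is small where $G$ is large:}
Put
\[
 v^\sharp(z)=\int_0^1\int_\T v(\varphi_z(r\zeta))\,dm(\zeta)\,2r\,dr .
\]
Then $v^\sharp\le h$ for every harmonic majorant $h$ of $v$. Since $G(\varphi_z(w))\le G(z)+1+\beta(0,w)$, Jensen's inequality gives $e^{v^\sharp}\le G+C_0$, with $C_0$ absolute. Writing $\rho=\rho(z,w)$, define
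\[
 k(z,w)=\int_0^1\log^+\frac r\rho\;2r\,dr=\log\frac1\rho-\frac{1-\rho^2}2\ \ge\ \frac{(1-\rho^2)^2}4 .
\]
By Jensen's formula, at every point where $G(z)>0$,
\begin{equation}\label{mass}
 \int_\D k(z,w)\,d\nu(w)=v^\sharp(z)-v(z)\le\frac{C_0}{G(z)}.
\end{equation}
In particular, $\int(1-|w|)^2\,d\nu(w)<\infty$.

\step{2}{Definition of $g$:}
Put $\sigma=\nu-\nu_Z$ and
\[
 H(z)=\frac12\int_\D\frac{|z|^2(1-|w|^2)^2}{|1-\bar wz|^2}\,d\sigma(w).
\]
This is a smooth nonnegative function with $H(0)=0$. A computation gives
\[
 k(z,w)-\frac{|z|^2(1-|w|^2)^2}{2|1-\bar wz|^2}
 =\log\frac1{\rho(z,w)}-(1-|w|^2)\Bigl(\Re\frac1{1-\bar wz}-\frac12\Bigr),
\]
whose Laplacian in $z$ is $-2\pi\delta_w$. Both terms on the left are $O((1-|w|)^2)$ as $|w|\to1$, locally uniformly in $z$. Hence $v+\int k(\cdot,w)\,d\sigma(w)-H$ is locally integrable and has Laplacian $2\pi\nu_Z$. By Weyl's lemma, it agrees almost everywhere with $\log|g|$ for an analytic function $g$ with zero sequence $Z$. Since $0\le\sigma\le\nu$, \eqref{mass} gives
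\[
 v-H\le\log|g|\le v^\sharp-H\qquad\text{almost everywhere.}
\]
Averaging over small discs shows that the first inequality holds everywhere, so $|g(0)|\ge G(0)$. The second inequality and the continuity of $g$ give $\log|g|\le h$. They also give $|g|\le(G(z)+C_0+1)e^{-H}$ on $D(z)$. Therefore
\begin{equation}\label{increment}
 |g(w)|-|g(z)|\le C_0+1+G(z)\bigl|e^{-H(w)}-e^{-H(z)}\bigr|,\qquad w\in D(z).
\end{equation}

\step{3}{The Bloch estimate:}
We claim that if $R=G(z)$ exceeds an absolute constant, then
\begin{equation}\label{gradH}
 (1-|z|)|\nabla H(z)|\lesssim\frac{1+H(z)}R .
\end{equation}
Put $\delta=1-|z|$. For $j\ge0$ with $2^j\delta\le2$, let
\[
 E_j=\{w:2^j\delta\le|1-\bar wz|<2^{j+1}\delta\},\qquad
 I_j=\int_{E_j}\frac{(1-|w|^2)^2}{|1-\bar wz|^2}\,d\sigma(w).
\]
The sets $E_j$ cover $\D$, and differentiation gives
\[
 \delta|\nabla H(z)|\le\int_\D\frac{\delta(1-|w|^2)^2}{|1-\bar wz|^3}\,d\sigma(w)\le\sum_j2^{-j}I_j .
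\]
Let $z_j$ be the point of the segment $[0,z]$ with $1-|z_j|=\min(1,2^j\delta)$. Then $\beta(z,z_j)\le j+1$. For $w\in E_j$ we have $|1-\bar wz_j|\le3\cdot2^j\delta$, and hence
\[
 1-\rho(z_j,w)^2\gtrsim\frac{1-|w|^2}{|1-\bar wz|}.
\]
If $2^j\le R$, then $G(z_j)\ge R-j-2\ge R/2$, so \eqref{mass} at $z_j$ gives $I_j\lesssim1/R$. Indices with $2^j>R$ occur only if $|z|\ge1/2$, and their total contribution is at most $R^{-1}\sum_jI_j\le8H(z)/R$. This proves \eqref{gradH}.

It follows that $(1-|z|)|\nabla e^{-H}|\lesssim1/G$ wherever $G$ is large. Thus the right-hand side of \eqref{increment} is at most an absolute constant $C_1$, whether or not $G(z)$ is large. So $|g|\le M:=|g(z)|+C_1$ on $D(z)$, and the Schwarz--Pick lemma in this disc gives
\[
 (1-|z|^2)|g'(z)|\lesssim\frac{M^2-|g(z)|^2}M\le2C_1 .\qedhere
\]
\end{proof}

\begin{remark}[Zero sequences]
Taking $G=|f|$, where $\norm f_*\le1$, we obtain the Bloch analogue of Horowitz's theorem \cite{Hor}: every subsequence of the zero sequence of a nonzero Bloch function is again the zero sequence of a Bloch function.
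\end{remark}

\subsection{Proof of the criterion}

Part (a) of the next lemma, and the treatment of outer factors in (b), go back to Brown and Shields \cite{BS}. We also use a theorem of Wolff \cite{Wol}: for every $f\in H^\infty$ there is a bounded outer function $\phi$ with $\phi f\in\mathrm{VMOA}$, and hence $\phi f\in\B_0$. Recall that a bounded sequence in $\B$ which converges pointwise converges weak-star.

\begin{lemma}\label{LEM:reduction}
\begin{enumerate}
 \item[(a)] If $f,g\in\B$ and $g/f\in H^\infty$, then $g\in[f]$.
 \item[(b)] If $f\in H^\infty$, there is $\phi\in H^\infty$ with $\phi f\in\B_0$ and $[\phi f]=[f]$.
 \item[(c)] A nonzero function $f\in\B_0\cup H^\infty$ is cyclic if and only if
 \begin{equation}\label{sup}
  \sup\{|g(0)|:\norm g_*\le1,\ g/f\in H^\infty\}=\infty .
 \end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $h=g/f$ and $h_r(z)=h(rz)$. The Taylor polynomials of $h_r$ converge in $C^1(\overline\D)$, so $h_rf\in[f]$. Write $h_rf=g_r+h_r(f-f_r)$. We have
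\[
 (1-|z|^2)|h_r'(z)|\,|f(z)-f(rz)|\le\norm h_\infty\norm f_*\frac{1-|z|^2}{1-r^2|z|^2}\,\beta(z,rz)\lesssim\norm h_\infty\norm f_* .
\]
Hence the functions $h_rf$ are bounded in $\B$. They tend pointwise to $g$ as $r\to1$.

(b) Take $\phi$ from Wolff's theorem. Let $\phi_j$ be the outer function with boundary modulus $\min(1,j|\phi|)$ and $\phi_j(0)>0$. By (a), $\phi_jf\in[\phi f]$. Since $\phi_jf\to f$ boundedly and pointwise, $f\in[\phi f]$. The reverse inclusion follows from (a).

(c) If \eqref{sup} holds, then $1$ is a norm limit of functions $g/g(0)$, which lie in $[f]$ by (a). Conversely, let $f$ be cyclic. By (b), we may assume that $f\in\B_0$. There are then polynomials $P_j$ with $\norm{P_jf-1}_\B\to0$, and suitable scalar multiples of $P_jf$ give \eqref{sup}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:cyclic}]
We may assume that $\norm f_*\le1$ and $t\ge1$. The operator $\TT$ preserves positivity, continuity and order, and $\TT(t|f|)\le t|f|$. Hence $G_t=\lim_n\TT^n(t|f|)$ exists and increases with $t$.

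\step{1}{(i) implies (ii):}
Suppose that $\norm g_*\le1$ and $|g|\le t|f|$. Then $|g|$ is $1$-slow and $\log|g|\le\A\log|g|$. By induction, $|g|\le\TT^n(t|f|)$ for all $n$, so $|g|\le G_t$. Now (ii) follows from \eqref{sup}. The choice $g=f$ also shows, whether or not $f$ is cyclic, that $|f|\le G_t\le t|f|$.

\step{2}{(ii) implies (iii):}
Passing to the limit in the iteration, we see that $G_t$ is $1$-slow and that the locally bounded function $v=\log G_t$ satisfies $v\le\A v$. One further average makes it subharmonic. Let $d\Lambda=(1-|z|^2)^{-2}dA$, and put
\[
 J(z,w)=\log^+\frac{\tanh1}{\rho(z,w)},\qquad
 \tilde v(w)=\frac1{c_0}\int_\D J(z,w)v(z)\,d\Lambda(z),
\]
where $c_0=\int J(z,w)\,d\Lambda(z)$ does not depend on $w$. The function $\tilde v$ is continuous. For $0\le\psi\in C_c^\infty(\D)$, Jensen's formula reads
\[
 \int_\D J(z,w)\Delta\psi(w)\,dA(w)=2\pi(\A\psi-\psi)(z).
\]
Since $\A$ is symmetric with respect to the invariant measure $\Lambda$,
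\[
 \frac{c_0}{2\pi}\int_\D\tilde v\,\Delta\psi\,dA=\int_\D v\,(\A\psi-\psi)\,d\Lambda=\int_\D(\A v-v)\psi\,d\Lambda\ge0 .
\]
Thus $\tilde v$ is subharmonic. As $\tilde v(w)$ is a radial average of $v$ over $D(w)$, we have $e^{\tilde v}\le t|f|$ and $|e^{\tilde v}-G_t|\le1$. The functions $G=e^{\tilde v}/3$ therefore satisfy (iii).

\step{3}{(iii) implies (i):}
Let $G\le t|f|$ be as in (iii). Apply Theorem~\ref{THM:multiplier} with $Z$ empty and $h=\log(t|f|)$. We obtain $g$ with $\norm g_*\lesssim1$, $|g|\le t|f|$ and $|g(0)|\ge G(0)$. This gives \eqref{sup}.
\end{proof}

\section{Constructing the inner function}\label{SEC:example}

\subsection{Outline of the construction}

We shall lift $e^{-\tau w}$ to $\D$ by the covering map of a punctured half-plane. The punctures make the hyperbolic density exponentially large, except on the teeth of a comb. Between the teeth, a slow function may thus grow exponentially, which leaves room to cancel the decay of $e^{-\tau w}$. On a tooth, however, its logarithm must be nearly constant if its values are large. Arranging this forces additional growth between the teeth, at a rate proportional to $\tau$. The metric permits that growth only when $\tau$ is small.

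\subsection{The domain}

Fix $c=e^{20}$, and consider the map
\[
 \zeta=x+iy=w-\log(w+c),\qquad \Re w>0 .
\]
Its derivative differs from $1$ by at most $1/c$, so it is conformal and bi-Lipschitz. Its image is a domain
\[
 U=\{x>-L(y)\},\qquad L\ge20,\qquad |L'|\le\tfrac1{10},\qquad e^{L(y)}\asymp1+|y| .
\]
From now on, $w$ is regarded as a function of $\zeta\in U$. On $U$ we have
\begin{equation}\label{Ufacts}
 \Re w\ge x,\qquad |w|+e^{-x}\lesssim1+|\zeta| .
\end{equation}
For $n\in\mathbb Z$, the function $s_n=(-1)^ne^{-\zeta}$ maps the strip $\Sigma_n=\{|y-\pi n|<\pi\}$ onto $\mathbb C\setminus(-\infty,0]$. Define the teeth and their cores by
\[
 \begin{aligned}
 T_n&=\{\zeta\in\Sigma_n:\Re s_n>10^4,\ |\Im s_n|<1\},\\
 T_n'&=\{\zeta\in\Sigma_n:\Re s_n>10^4+1,\ |\Im s_n|<\tfrac12\}.
 \end{aligned}
\]
The point $\zeta_n=-10+i\pi n$ belongs to $T_n'\cap U$.

For $j,n\in\mathbb Z$, divide each side of $[j,j+1]\times[\pi n,\pi(n+1)]$ into $2^{|j|+|n|}$ equal parts. Let $X$ be the set of centres of all the resulting rectangles, and put
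\[
 \Omega=U\setminus\Bigl(X\setminus\bigcup_nT_n'\Bigr).
\]
Let $\Pi:\D\to\Omega$ be a universal covering map with $\Pi(0)=\zeta_0$, and set
\[
 S=\exp(-w\circ\Pi).
\]
The function $w\circ\Pi$ has positive real part, and hence finite radial limits almost everywhere. The corresponding limits of the covering map $\Pi$ lie on $\partial\Omega$. Each of the countably many punctures is attained only on a null set. Thus $S$ is a singular inner function.

The hyperbolic density $\lambda_\Omega$ satisfies $\lambda_\Omega\le1/\dist(\cdot,\partial\Omega)$, and
\begin{equation}\label{density}
 \lambda_\Omega\gtrsim\frac1{\Re w}\quad\text{on }\Omega,\qquad
 \lambda_\Omega\gtrsim e^{|\zeta|/5}\quad\text{on }\Omega\setminus\bigcup_nT_n .
\end{equation}
The first bound follows from $\Omega\subset U$, and it implies the second on bounded sets. For large $|\zeta|$, note that the mesh of $X$ near $\zeta$ is comparable to $\delta=2^{-|x|-|y|/\pi}\le e^{-|\zeta|/5}$. If $\zeta\in\Omega$ lies outside the teeth, its distance from the cores is $\gtrsim\min(1,e^x)\gtrsim(1+|\zeta|)^{-1}$, which is much larger than $\delta$. So there are points $a,b\notin\Omega$ with $|a-b|\asymp\delta$ and $|\zeta-a|\lesssim\delta$. Comparison with $\mathbb C\setminus\{a,b\}$ gives $\lambda_\Omega(\zeta)\gtrsim1/\delta$.

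\subsection{Large powers}

\begin{prop}\label{PROP:large}
If $\tau$ is sufficiently large, then $S^\tau$ is not cyclic.
\end{prop}

\begin{proof}
Suppose that $S^\tau$ is cyclic. By Lemma~\ref{LEM:reduction}, there are $g$ and $t$ with $\norm g_*\le1$, $|g(0)|\ge1$ and $|g|\le t|S|^\tau$. We shall bound $\tau$ by an absolute constant. Put
\[
 G(\zeta)=\sup_{\Pi(z)=\zeta}|g(z)|\le te^{-\tau\Re w},\qquad G^*=\sup_nG(\zeta_n)\in[1,t].
\]
Lifting paths shows that $G$ is $1$-Lipschitz for the hyperbolic metric of $\Omega$. The function $v=\log(G/G^*)$ is therefore upper semicontinuous. It is locally a supremum of subharmonic functions, so it is subharmonic. Being bounded above, it extends subharmonically to $U$.

By \eqref{Ufacts}, $v+\tau x$ is bounded above. Let $m$ be the supremum of $v$ on the line $x=-11$. The maximum principle in $\{x>-11\}$ gives $v\le m-\tau$ on the line $x=-10$. Since $\sup_nv(\zeta_n)=0$, we have $\tau\le m<\infty$.

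Now put $L_n=\lfloor L(\pi n)\rfloor-2$, so that $e^{L_n}\asymp1+|n|$. The rectangle
\[
 Q_n=[-L_n,-10]\times[\pi n,\pi(n+1)]
\]
lies in $U$, at distance at least $1$ from $\partial U$. Its horizontal sides run along the middle of two cores, and on them $\dist(\zeta,\partial\Omega)\gtrsim e^x$. Integrating from $\zeta_n$ or $\zeta_{n+1}$ gives $G\le G^*+Ce^{-x}$, and so $v+x\le C$ on these sides. On the left side we have $\dist(\zeta,\partial\Omega)\gtrsim2^{-L_n-|n|}$, because $L_n$ is an integer. Integrating from a corner gives $v\lesssim L_n+|n|\lesssim e^{L_n}$ there. On the right side, $v\le m$.

In a half-strip of width $\pi$, the harmonic measure of the end, seen from distance $d$, is at most $\frac2\pi\arctan(1/\sinh d)$. Seen from a point of $Q_n$ with $x=-11$, the left side thus has harmonic measure $\lesssim e^{-L_n}$, and the right side has harmonic measure less than $1/2$. Applying this to the subharmonic function $v+x$, for every $n$, we obtain $m\le C+m/2$. Hence $\tau\le m\le2C$.
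\end{proof}

\subsection{Small powers}

The following lemma flattens a harmonic function on one tooth without changing it on the others.

\begin{lemma}[Flattening lemma]\label{LEM:flat}
Let $u$ be nonconstant and harmonic in $U$, and suppose that
\[
 \kappa_n=\sup\{|\nabla u(\zeta)|:\zeta\in U\cap\Sigma_n,\ x<0\}<\infty .
\]
There is a bounded, locally Lipschitz, subharmonic function $e_n$ on $U$ such that $u+e_n=u(\zeta_n)$ on $T_n\cap U$, $e_n=0$ on all other teeth, and
\[
 |e_n|+|\nabla e_n|\lesssim\kappa_n(1+|\zeta|)\qquad\text{almost everywhere.}
\]
\end{lemma}

\begin{proof}
Consider the entire function
\[
 \Phi(s)=1000\Bigl(\frac{\sin(s-100)}{s-100}\Bigr)^2 .
\]
We have $|\sin(s-100)|^2\le2.4$ for $|\Im s|\le1$, and $\Phi(100+i\eta)\ge1000(1+\eta^2/3)$ for real $\eta$. Consequently:
\begin{enumerate}
 \item[(a)] $|\Phi(s)|<1$ if $\Re s\le1$ and $|\Im s|\le1$;
 \item[(b)] $|\Phi(s)|>|s|$ if $\Re s=100$;
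 \item[(c)] $|\Phi(s)|<1/|s|$ if $\Re s\ge10^4$ and $|\Im s|\le1$.
\end{enumerate}
Write $s=s_n(\zeta)$ and $V=\{\zeta\in U\cap\Sigma_n:\Re s\ge100\}$. A point of $V$ can be joined to $\zeta_n$ within $U$ by a horizontal segment followed by a vertical one, of total length $\lesssim|x|=\log|s|$. Thus
\[
 |u-u(\zeta_n)|\le\kappa\log|s|\quad\text{on }V,
\]
where $\kappa$ is an absolute multiple of $\kappa_n$. Define
\[
 e_n=\begin{cases}
 \max\{\kappa\log|\Phi(s)|,\ u(\zeta_n)-u\}&\text{on }V,\\
 \kappa\log^+|\Phi(s)|&\text{on }(U\cap\Sigma_n)\setminus V,\\
 0&\text{on }U\setminus\Sigma_n .
 \end{cases}
\]
By (b), the first two formulas agree near the curve $\Re s=100$. By (a), the last two agree near $\partial\Sigma_n$. Hence $e_n$ is subharmonic. By (c), it equals $u(\zeta_n)-u$ on $T_n\cap U$. By (a), it vanishes on the other teeth and for $x\ge0$, so its support is bounded.

Finally, $\log|\Phi(s)|\lesssim1+|s|$, and $e_n\ge-\kappa\log^+|s|$. Where $e_n=\kappa\log|\Phi(s)|$, we thus have $|\Phi(s)|\ge\min(1,1/|s|)$. At such points either $|s-100|\le1$ or $|\sin(s-100)|\gtrsim1$, and in both cases $|\Phi'/\Phi|\lesssim1$. Since $|s_n'|=|s_n|=e^{-x}$, the stated bounds follow from \eqref{Ufacts}.
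\end{proof}

\begin{prop}\label{PROP:small}
If $\tau>0$ is sufficiently small, then $S^\tau$ is cyclic.
\end{prop}

\begin{proof}
Let $\tau\le1$. For $Y\ge1/\tau$, define a harmonic function on $U$ by
\[
 u=\log\frac Y{|w+Y|}-\tau\Re\frac{w^2}{w+Y}.
\]
Since $w^2/(w+Y)=w-wY/(w+Y)$ and $|w+Y|\ge\max(|w|,Y)$, we have
\begin{equation}\label{ubounds}
 u\le\tau|w|,\qquad |\nabla u|\lesssim\tau,\qquad e^u\le\frac{Ye^{\tau Y}}{|w+Y|}\,e^{-\tau\Re w}.
\end{equation}
As $Y\to\infty$, both $u$ and $\nabla u$ tend to zero uniformly on bounded subsets of $U$. In Lemma~\ref{LEM:flat} we therefore have $\kappa_n\lesssim\tau$, and $\kappa_n\to0$ as $Y\to\infty$ for each fixed $n$. Put
\[
 v=u+\sum_{|n|\le N}e_n,\qquad G=e^v .
\]
Then $v$ is subharmonic, $Ge^{\tau\Re w}$ is bounded, and $G(\zeta_0)=e^{u(\zeta_0)}$.

Each point lies in at most two of the strips $\Sigma_n$. Hence
\[
 v\le C_2\tau(1+|\zeta|),\qquad |\nabla v|\lesssim1+|\zeta|,
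\]
with $C_2$ absolute. Moreover, $\nabla v\to0$ uniformly on bounded sets as $Y\to\infty$, and this convergence is uniform in $N$. Assume that $C_2\tau\le1/10$, and let $\eps>0$. Since $e^{-|\zeta|/5}|\nabla G|\lesssim e^{-|\zeta|/10}|\nabla v|$, the second bound in \eqref{density} allows us to fix $Y$ so that, for every $N$, we have $G(\zeta_0)\ge1/2$ and
\begin{equation}\label{Glip}
 |\nabla G|\le\eps\lambda_\Omega
\end{equation}
almost everywhere outside the teeth.

On $T_n\cap U$ with $|n|\le N$, the function $G$ is constant. On the remaining teeth $G=e^u$, and \eqref{density} and \eqref{ubounds} give
\[
 \frac{|\nabla G|}{\lambda_\Omega}\lesssim\tau(\Re w)e^{-\tau\Re w}\,\frac{Ye^{\tau Y}}{|w+Y|}\le\frac{Ye^{\tau Y}}{|w+Y|}.
\]
For large $N$, \eqref{Glip} therefore holds almost everywhere in $\Omega$. The function $\eps^{-1}G\circ\Pi$ is then $1$-slow, has subharmonic logarithm, and is bounded by a multiple of $|S|^\tau$. Its value at the origin is at least $1/(2\eps)$. Theorem~\ref{THM:cyclic} shows that $S^\tau$ is cyclic.
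\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:threshold} and Corollary~\ref{COR:square}]
Let $\tau_0$ be the supremum of those $\tau$ for which $S^\tau$ is cyclic. By the two propositions, $0<\tau_0<\infty$. By Lemma~\ref{LEM:reduction}(a), $S^\tau$ is cyclic for all $0<\tau<\tau_0$. The singular measure $\mu$ of $S^{\tau_0}$ proves the theorem.

The function $\Theta=S_{2\mu/3}$ is cyclic, and $\Theta^2$ is not. Lemma~\ref{LEM:reduction}(b) gives a bounded cyclic function $f=\phi\Theta\in\B_0$. Since $f^2\in[\Theta^2]$, its square is not cyclic.
\end{proof}

\section{Proof of the distance formula}\label{SEC:distance}

\subsection{Superharmonic approximants}

Let $u=u_\lambda$. The function $z\mapsto\sup_{D(z)}u$ is lower semicontinuous and is at most $u+\norm f_*$. Thus $\K u$ exists, and in the same way so do all $\K^nu$, with $u\le\K^nu\le u+n\norm f_*$. The operator $\K$ preserves order and commutes with the addition of constants. Writing $a_n=a_n(f)$, we get
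\[
 \K^{n+j}u\le\K^n(u+a_j)\le u+a_n+a_j .
\]
So $(a_n)$ is subadditive, and $\lim a_n/n=\inf a_n/n$.

\begin{lemma}\label{LEM:super}
\begin{enumerate}
 \item[(a)] If $p$ is superharmonic and $\eps$-slow, and $|p-u|\le M$, then $\K^nu\le u+2M+n\eps$ for all $n$.
 \item[(b)] For every $n$, there is an $(a_n/n)$-slow superharmonic function $p$ with $u\le p\le u+a_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $\K p\le p+\eps$, so $\K^nu\le p+M+n\eps$. For (b), put
\[
 p=\frac1n\sum_{j=1}^n\K^ju .
\]
This function is superharmonic, and $u\le p\le\K^nu\le u+a_n$. If $w\in D(z)$, then $\K^ju(w)\le\K^{j+1}u(z)$. Hence
\[
 p(w)-p(z)\le\frac{\K^{n+1}u(z)-\K u(z)}n\le\frac{a_n}n .\qedhere
\]
\end{proof}

We shall smooth functions by averaging over $D(z)$ against a fixed smooth, nonnegative, M\"obius invariant radial kernel of mass one. This averaging fixes harmonic functions. It commutes with the invariant Laplacian, and so preserves superharmonicity. It turns an $\eps$-slow function into a smooth function $p$ with
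\begin{equation}\label{smooth}
 (1-|z|^2)|\nabla p|+(1-|z|^2)^2|\Delta p|\lesssim\eps .
\end{equation}
By invariance it suffices to check this at the origin, where it follows by subtracting a constant and differentiating the kernel.

\subsection{Two duality estimates}

A \emph{test function} is a complex function $k$ harmonic near $\overline\D$. We write $\norm k_1=\int_\T|k|\,dm$. For $u$ harmonic in $\D$, put
\[
 \langle u,k\rangle=\lim_{r\to1}\int_\T u(r\zeta)k(\zeta)\,dm(\zeta).
\]
Since the circular means of a subharmonic function $s\ge0$ increase,
\begin{equation}\label{weight}
 \int_\D s(z)\,\frac{\log(1/|z|)}{1-|z|^2}\,dA(z)\lesssim\int_\D s\,dA .
\end{equation}

\begin{lemma}\label{LEM:HB}
Let $N$ be a seminorm on the test functions with $N(k)\le\int_\D|\nabla k|\,dA$. Suppose that $u$ is harmonic and $|\langle u,k\rangle|\le M\norm k_1+\eps N(k)$ for all $k$. Then $u=b+g$, where $b$ and $g$ are harmonic and
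\[
 |b|\le M,\qquad |\langle g,k\rangle|\le\eps N(k),\qquad (1-|z|)|\nabla g(z)|\lesssim\eps .
\]
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $\langle u,\cdot\rangle$ is the sum of two functionals, dominated by $M\norm\cdot_1$ and $\eps N$ respectively. The first is represented by a harmonic function $b$ with $|b|\le M$. Put $g=u-b$. Then $g(z)=\langle g,P_z\rangle$, where $P_z(w)=\Re\frac{1+\bar zw}{1-\bar zw}$. If $k$ is a first derivative of $P_z$ with respect to $z$ or $\bar z$, then
\[
 N(k)\lesssim\int_\D\frac{dA(w)}{|1-\bar zw|^3}\lesssim\frac1{1-|z|}.\qedhere
\]
\end{proof}

The first estimate combines two one-sided approximants into a harmonic one.

\begin{prop}\label{PROP:harmonic}
Let $u$ be real and harmonic, with $u(0)=0$. Let $p$ be superharmonic and $q$ subharmonic, both $\eps$-slow, with
\[
 u-M\le q\le u\le p\le u+M .
\]
Then, for every test function $k$,
\[
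 |\langle u,k\rangle|\le M\norm k_1+C\eps\int_\D|\nabla k|\,dA .
\]
\end{prop}

\begin{proof}
It suffices to bound $\langle u,k\rangle$ from above for real $k$. We smooth $p$ and $q$, and then dilate $u$, $p$ and $q$. We may thus assume that all three are smooth on $\overline\D$, and that $p$ and $q$ satisfy \eqref{smooth}. For $\delta>0$, put
\[
 \Gamma=\sqrt{k^2+\delta^2},\qquad k_\pm=\tfrac12(\Gamma\pm k),\qquad \Psi=pk_+-qk_--M\Gamma .
\]
Then $k_\pm>0$, $|\nabla k_\pm|\le|\nabla k|$ and $\Delta k_\pm=\frac12\Delta\Gamma\ge0$. Also $\Psi\ge uk-M\Gamma$ and $\Psi(0)\le0$. We compute
\[
 \Delta\Psi=k_+\Delta p-k_-\Delta q+\Bigl(\frac{p-q}2-M\Bigr)\Delta\Gamma+2\nabla p\cdot\nabla k_+-2\nabla q\cdot\nabla k_- .
\]
The first three terms are nonpositive, so $\Delta\Psi\le C\eps|\nabla k|/(1-|z|^2)$. Green's formula and \eqref{weight} give
\[
 \int_\T(uk-M\Gamma)\,dm\le\int_\T\Psi\,dm=\Psi(0)+\frac1{2\pi}\int_\D\Delta\Psi\,\log\frac1{|z|}\,dA\le C\eps\int_\D|\nabla k|\,dA .
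\]
Now let $\delta\to0$.
\end{proof}

The second estimate restores analyticity. It is essential that the constant does not depend on $\norm b_\infty$.

\begin{prop}\label{PROP:analytic}
Let $b=b_1+\overline{b_2}$ be bounded, where $b_1$ and $b_2$ are analytic and $b_2(0)=0$. Then
\[
 \dist_\B(b_1,H^\infty)\lesssim\norm{b_2}_* .
\]
\end{prop}

\begin{proof}
Put $M=\norm b_\infty$ and $\eps=\norm{b_2}_*$. We may assume that $\eps>0$. Write a test function as $k=k_1+\overline{k_2}$, with $k_1,k_2$ analytic and $k_2(0)=0$, and set $N(k)=\int_\D|k_2'|\,dA$. We claim that
\begin{equation}\label{claim}
 |\langle b_1,k\rangle|\lesssim\Bigl(M+\frac{M^2}\eps\Bigr)\norm k_1+\eps N(k).
\end{equation}
Given this, Lemma~\ref{LEM:HB} yields $b_1=h+g$, with $h$ bounded and $(1-|z|)|\nabla g|\lesssim\eps$. Since $N$ vanishes on analytic test functions, $\langle g,z^j\rangle=0$ for $j\ge0$. Thus $g$ is analytic and $g(0)=0$. It follows that $h\in H^\infty$ and $\norm{b_1-h}_\B\lesssim\eps$.

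To prove \eqref{claim}, put $d\omega=\log(1/|z|)\,dA$. The Littlewood--Paley identity gives
\[
 |\langle b_1,k\rangle|=\Bigl|\langle b,k\rangle-\int_\T\overline{b_2}\,k_1\,dm\Bigr|\le M\norm k_1+\frac2\pi\int_\D|b_2'||k_1'|\,d\omega .
\]
Let $E=\{|k_1'|>2|k_2'|\}$. By \eqref{weight}, the integral over $\D\setminus E$ is $\lesssim\eps N(k)$.

On $E$ we use $\Gamma=\sqrt{|k|^2+\delta^2}$. The real differential of $k$ has singular values
\[
 \sigma_1=|k_1'|+|k_2'|,\qquad \sigma_2=\bigl||k_1'|-|k_2'|\bigr| .
\]
Since $k$ is harmonic, $\Gamma\Delta\Gamma=\sigma_1^2+\sigma_2^2-|\nabla\Gamma|^2\ge\sigma_2^2$. In particular, $\Delta\Gamma\ge0$ everywhere, and $|k_1'|^2\le4\Gamma\Delta\Gamma$ on $E$. By the Cauchy--Schwarz inequality,
\[
 \int_E|b_2'||k_1'|\,d\omega\le2\Bigl(\int_\D\Gamma\,|b_2'|^2\,d\omega\Bigr)^{1/2}\Bigl(\int_\D\Delta\Gamma\,d\omega\Bigr)^{1/2}.
\]
By Green's formula, the last integral is at most $2\pi(\norm k_1+\delta)$. Since $|b|\le M$, the measure $|\nabla b|^2d\omega$ is a Carleson measure of norm $\lesssim M^2$, see \cite[Chapter~VI]{Gar}. As $|b_2'|\le|\nabla b|$, Carleson's embedding theorem for $H^1$ gives
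\[
 \int_\D\Gamma\,|b_2'|^2\,d\omega\lesssim M^2\bigl(\norm{k_1}_1+\norm{k_2}_1+\delta\bigr).
\]
Here $\norm{k_1}_1\le\norm k_1+\norm{k_2}_1$, and integration along radii gives $\norm{k_2}_1\lesssim N(k)$. Letting $\delta\to0$, we obtain
\[
 \int_E|b_2'||k_1'|\,d\omega\lesssim M\bigl(\norm k_1+N(k)\bigr)^{1/2}\norm k_1^{1/2}\le\Bigl(M+\frac{M^2}\eps\Bigr)\norm k_1+\eps N(k).
\]
This proves \eqref{claim}.
\end{proof}

\subsection{Assembling the estimates}

\begin{proof}[Proof of Theorem~\ref{THM:distance}]
\step{1}{The lower bound:}
Let $h\in H^\infty$. Lemma~\ref{LEM:super}(a), with $p=\Re(\lambda(f-h))$, gives $a_n\le2\norm h_\infty+n\norm{f-h}_*$. Hence $\lim a_n/n\le\dist_\B(f,H^\infty)$.

\step{2}{The upper bound:}
We may assume that $f(0)=0$. Fix $n$, and put $\eps=a_n/n$. Let $u$ be $\Re f$ or $\Im f$. Lemma~\ref{LEM:super}(b), applied to $u$ and $-u$, provides the functions $p$ and $-q$ of Proposition~\ref{PROP:harmonic}, with $M=a_n$. Consequently,
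\[
 |\langle f,k\rangle|\le2a_n\norm k_1+C\eps\int_\D|\nabla k|\,dA .
\]
By Lemma~\ref{LEM:HB}, $f=b+g$, where $b$ is bounded and harmonic and $(1-|z|)|\nabla g|\lesssim\eps$. Write $b=b_1+\overline{b_2}$ with $b_2(0)=0$. Since $f$ is analytic,
\[
 (f-b_1)'=\partial g,\qquad \overline{b_2'}=-\bar\partial g .
\]
Thus $\norm{f-b_1}_*+\norm{b_2}_*\lesssim\eps$. Proposition~\ref{PROP:analytic} now gives $\dist_\B(f,H^\infty)\lesssim a_n/n$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{COR:conformal}]
In view of \eqref{metric}, only the upper bound is needed. Let $\eps>\ell(f)$. There is $M\ge\eps$ such that $|f(z)-f(w)|\le M+\eps\beta(z,w)$ for all $z,w$. Write
\[
 \nabla_h=(1-|z|^2)\nabla,\qquad \Delta_h=(1-|z|^2)^2\Delta,\qquad u=u_\lambda .
\]
The function $\sup_w\bigl(u(w)-\eps\beta(\cdot,w)\bigr)$ is $\eps$-slow and lies between $u$ and $u+M$. Smoothing it, we obtain a function $b$ with
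\[
 0\le b\le M,\qquad |\nabla_h(u+b)|+|\Delta_hb|\lesssim\eps .
\]
Put $s=\log\bigl((1-|z|^2)|f'(z)|/\eps\bigr)$. This function is bounded above, and $\Delta_hs=-4$. Bieberbach's inequality for the second coefficient gives $|\nabla_hs|\le4$.

Let $R=M/\eps$. Choose a smooth function $0\le\chi\le1$ which vanishes on $(-\infty,-R]$, equals $1$ on $[0,\infty)$, and satisfies $|\chi'|+|\chi''|\lesssim1/R$. Where $s\le0$, we have $|\nabla_hu|\le\eps$, and hence $|\nabla_hb|\lesssim\eps$. The product rule therefore shows that $p_0=u+\chi(s)b$ satisfies
\[
 |\nabla_hp_0|\lesssim\eps,\qquad |\Delta_hp_0|\le C_3\eps\,\mathbf 1_{\{s\ge-R\}},
\]
with $C_3$ absolute. Let $\theta(x)=8\log(1+e^{x/8})$. Then $0<\theta'<1$ and $0<\theta''\le\theta'/8$, so
\[
 \Delta_h\bigl(\theta(s+R)\bigr)\le-2\theta'(s+R)\le-\mathbf 1_{\{s\ge-R\}} .
\]
Hence $p=p_0+C_3\eps\,\theta(s+R)$ is superharmonic and $C\eps$-slow. Moreover, $p-u$ is bounded, uniformly in $\lambda$. Lemma~\ref{LEM:super}(a) gives $\lim a_n/n\lesssim\eps$, and Theorem~\ref{THM:distance} completes the proof.
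\end{proof}

\end{document}
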